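\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\T}{\mathbb T}\newcommand{\OO}{\mathcal O}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\rhob}{\bar\rho}\newcommand{\XX}{\mathfrak X}
\newcommand{\LL}{\mathcal L}\newcommand{\DD}{\mathcal D}\newcommand{\WW}{\mathcal W}
\newcommand{\NN}{\mathcal N}\newcommand{\cA}{\mathcal A}\newcommand{\cS}{\mathcal S}
\newcommand{\BB}{\mathcal B}\newcommand{\FF}{\mathcal F}
\newcommand{\bm}{\mathbf m}\newcommand{\bn}{\mathbf n}\newcommand{\be}{\mathbf e}
\newcommand{\fa}{\mathfrak a}\newcommand{\rker}{\overline{\ker}}
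\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Limits of modular Galois representations]{Limits of modular Galois representations and their $p$-adic distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a generic residual representation, we prove that the Galois representations of eigenforms of fixed level are $p$-adically equidistributed as the weight grows, and we characterise their limits by a condition at $p$. In the setting of the infinite fern of Gouv\^ea and Mazur, the $p$-adic closure of the modular points has positive measure but is nowhere dense.
\end{abstract}

\maketitle

This paper determines which $p$-adic Galois representations are limits of the representations $\rho_f$ attached to eigenforms of a fixed level, and how the $\rho_f$ are distributed as the weight grows. Convergence means uniform trace-convergence, in the sense of Bella\"iche, Chenevier, Khare and Larsen \cite{BCKL}. Modular points are Zariski dense in deformation space by work of Gouv\^ea and Mazur \cite{GM}. That says little about the $p$-adic topology, and the questions of $p$-adic density and equidistribution were put forward by Buzzard and Gee \cite[\S1.1]{BG}.

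Fix a prime $p\ge 11$, an integer $N$ prime to $p$, and an absolutely irreducible $\rhob\colon G_\Q\to\GL_2(\F)$, over a finite field of characteristic $p$, which comes from level $\Gamma_0(N)$. We assume throughout that $\rhob$ is \emph{generic}: $\rhob|_{G_{\Q_p}}$ is indecomposable, and its restriction to inertia is a twist of
$$\begin{pmatrix}\omega^{a+1}&*\\0&1\end{pmatrix}\quad\text{or}\quad\omega_2^{a+1}\oplus\omega_2^{p(a+1)},\qquad 3\le a\le p-4 .$$
Write $\varepsilon=\omega\langle\varepsilon\rangle$ for the cyclotomic character, and $\det\rhob=\omega^{\kappa_0+1}$. The integers $\kappa_0$ and $a$ are even. Let $\T$ be the $\rhob$-component of the big Hecke algebra of tame level $\Gamma_0(N)$, with determinant fixed to be $\varepsilon\omega^{\kappa_0}$. Let $\XX$ be its set of points over the ring of integers $\OO_p$ of $\C_p$. An eigenform $f$ of weight $k$ lifting $\rhob$ gives a point $x_f\in\XX$, with representation $\rho_f\otimes\langle\varepsilon\rangle^{1-k/2}$. We call $Z$ the closure of the set of $x_f$ with $f$ of level $N$.

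Our first result (Theorem~\ref{equi}) is a $p$-adic analogue of the vertical Sato--Tate theorem. For each $\kappa\in\Z_p$ there is a compactly supported probability measure $\mu_\kappa$ on $\XX$ for which the forms of weight $k$ become equidistributed as $k\to\infty$ with $k-2\to\kappa$. The error term is bounded. If $U$ is a congruence class modulo $p^m$, and $d_k$ is the number of forms of weight $k$, then $U$ contains
$$\mu_{k-2}(U)\,d_k+O(1)$$
of them, and $\mu_{k-2}(U)$ is a rational number depending periodically on $k$.

The second result (Theorem~\ref{local}) is a statement of Fontaine--Mazur type for limits. A pro-modular lift of $\rhob$ of tame level $N$ is a limit of representations $\rho_f$ of level $N$ if and only if its restriction to $G_{\Q_p}$ is a limit of irreducible crystalline representations with Hodge--Tate weights $\{0,k_n-1\}$.

The third result (Theorem~\ref{fern}) describes $Z$ and $\mu_\kappa$ under a multiplicity one hypothesis. This holds, for instance, for Ramanujan's form of weight $12$ modulo $17$ or $19$. Then $\XX(\Z_p)\cong\Z_p^2$. We show that $Z\cap\XX(\Z_p)$ has positive Haar measure, equal to $\frac12+O(\frac1p)$, and that it is nowhere dense. In a suitable coordinate, $\mu_\kappa$ is Haar measure on $\Z_p$ outside a set of mass $O(\frac1p)$.

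The proofs rest on one observation. Acting on Laurent series, completed homology turns a point of $\XX$ into a differential system of rank two on an annulus, resembling a Dirac operator. Limits of eigenforms lie in the spectrum of that operator, and $\mu_\kappa$ is its density of states. Forms that are new at $p$ force gaps in the spectrum to open. The systems are studied in the first part of the paper, attached to Hecke algebras in the second, and applied in the third.

Limits of Galois representations were studied in \cite{Kh,BCKL}, and limits of eigenforms in \cite{CS}. Counting eigenforms modulo $p$ goes back to \cite{Jo}. The compactness of $Z$, which for us is an intermediate step, is the finiteness statement conjectured in \cite{KRW}, for our $\rhob$. The closest recent results are those of \cite{LTXZ} on the distribution of slopes, and of \cite{BBL} on the number of eigenforms on each component of a crystalline deformation space of fixed weight. Neither describes the limiting distribution of the representations themselves. Corollary~\ref{twins} is a qualitative form of a conjecture of Conti and Gr\"af \cite{CG}.

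Several ideas are borrowed. Section~1 adapts the KAM scheme of Eliasson \cite{El}, with the elimination of non-resonant terms used in \cite{HY}. It is also close to Frobenius descent in the theory of $p$-adic exponents \cite{CM}. Iwasawa algebras are viewed as rings of differential operators in \cite{AW}. The quadratic relations of Lemma~\ref{rel} are modelled on \cite{BHHMS}, and the use of power bases on \cite{LTXZ}. Formula \eqref{thouless} is an analogue of the Thouless formula.

\section{Differential systems on an annulus}

\subsection{Systems}
We normalise $v(p)=1$. A \emph{coefficient ring} is a $p$-adically complete, $p$-torsion-free commutative algebra $S$ over $\Z_p$ or $\OO_p$. We write $v(c)\ge r$, or $c\equiv0\bmod p^r$, if $c$ is divisible in $S$ by a scalar of valuation at least $r$. For matrices and series this is meant coefficient by coefficient.

For a commutative Banach $\Q_p$-algebra $B$, let $\LL_B$ be the Banach algebra of series $\sum_{n\in\Z}X^na_n(\theta)$, where the $a_n\colon\Z_p\to B$ are continuous and tend uniformly to $0$. The product is determined by $a(\theta)X=Xa(\theta+1)$, and $\LL_B=\LL_{\Q_p}\widehat\otimes B$.

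For $\nu\in\Z_p$, let $E_\nu$ be the $\C_p$-Banach space with orthonormal basis $X^n$, $n\in\nu+\Z$. The algebra $\LL_{\C_p}$ acts on it isometrically, with $\theta X^n=nX^n$. Its elements are \emph{limit-periodic}: they are norm limits of band matrices that commute with some $X^{p^l}$. For a Laurent series $Y$ we put $\dot Y=X\,dY/dX$.

Let $\iota$ be the involution of $M_2(\LL_B)$ which sends $X$ to $X^{-1}$ and $\theta$ to $-\theta$, and conjugates by $\mat0110$. It acts compatibly on $E_\nu^2$ when $2\nu\in\Z$. Put $\sigma=\mat100{-1}$ and $\tau=\mat01{-1}0$. The letter $m$ runs through the sequence
$$m_1=1,\qquad m_{i+1}=2^{m_i},$$
and we write $m'=2^m$.

\begin{definition}
A \emph{system} over $S$ is a series $A=\sum A_nX^n$ with $A_n\in M_2(S)$, $A_n\to0$ and $\iota A=-A$. Its constant term has the form $A_0=\lambda\sigma+b\tau$. We put $\Delta=\lambda^2-b^2$, so that $A_0^2=\Delta$.

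i) $A$ is \emph{initial} if $A=u\sigma+Q$ with $u\in S$ and $v(Q_n)\ge\frac12+\frac32|n|$ for all $n$.

ii) $A$ has \emph{level $m$} if $A_n=0$ unless $p^m\mid n$, if $v(A_n)\ge3m'+3|n|/p^m$ for $n\ne0$, and if $v(\Delta)\ge2m$.

iii) If $S$ is the ring of integers of a complete field $\Omega$, then $A$ is \emph{singular} if $\theta-A$ is not invertible in $M_2(\LL_\Omega)$.
\end{definition}

A \emph{gauge transformation} is a product $G$ of invertible $\iota$-invariant matrices of Laurent series over $S[1/p]$ and of \emph{shears} $G_j=\mathrm{diag}(X^{j/2},X^{-j/2})$, $j\in\Z$. It replaces $\theta-A$ by $G^{-1}(\theta-A)G$. Conjugation by a shear is an isometric automorphism of $M_2(\LL_\Omega)$, so gauge transformations preserve singularity.

\begin{lemma}\label{test}
Let $A$ be a singular system. In each case below the conclusion holds for some $n\in\Z_p$.

{\rm(a)} If $A$ is initial, then $v(u-n)\ge\frac12$.

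{\rm(b)} If $v(A-A_0)>3m'$, then $n-A_0$ has no inverse of valuation $\ge-3m'$. In particular $v(\Delta-n^2)\ge2m'$.

{\rm(c)} If $A$ has level $m$ and $v(b)\ge3m'$, then $v(\lambda-n)\ge3m'$.
\end{lemma}

\begin{proof}
Otherwise $\theta-A$ is a small perturbation of the invertible operator $\theta-u\sigma$, $\theta-A_0$ or $\theta-\lambda\sigma$ respectively. In (b), note that $(n-A_0)^{-1}=(n+A_0)/(n^2-\Delta)$.
\end{proof}

\subsection{Removing the non-resonant terms}
For $s>0$, write $v_s(F)\ge\eta$ if $v(F_n)\ge\eta+s|n|$ for all $n$. We work with matrix series supported on $p^l\Z$, for a fixed $l\ge0$. Suppose that an $\iota$-stable set of pairs (matrix position, exponent) has been declared \emph{resonant}, and write $F=F^{\rm res}+F^{\rm nr}$ accordingly.

\begin{lemma}\label{elim}
Let $A=C+F$, where $C$ is a constant system and $v_s(F)\ge\eta$. Suppose that $\nabla Y=\dot Y-[C,Y]$ has an inverse on non-resonant series which lowers $v_s$ by at most $c$, where $0\le c<\eta$. Then there is a gauge transformation $1+Y$, with $v_s(Y)\ge\eta-c$, taking $A$ to a system $C+F'$ such that
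$$v_s(F')\ge\eta,\qquad F'=(F+FY-YF')^{\rm res}.$$
\end{lemma}

\begin{proof}
The equation to solve is $\nabla Y+F'=F+FY-YF'$, with $Y$ non-resonant and $F'$ resonant. Substitute a pair $(Y,F')$ in the right side, and solve for the left side. This map preserves the stated bounds, and is a contraction for the valuation $\min(v_s(Y)+c,v_s(F'))$. So it has a unique fixed point. As $(\iota Y,-\iota F')$ is also a fixed point, the symmetry is preserved.
\end{proof}

By the \emph{$j$-resonant terms modulo $p^l$} we mean the diagonal terms with exponent $\equiv0$, the upper right terms with exponent $\equiv j$, and the lower left terms with exponent $\equiv-j$ modulo $p^l$. The shear $G_j$ moves them to exponents divisible by $p^l$, and subtracts $\frac j2\sigma$ from the system. Primes will denote the invariants of a new system $A'$.

\begin{lemma}\label{first}
Let $A=u\sigma+Q$ be initial, $|j|<p/2$, and $v(u-\frac j2)\ge\frac14$. A gauge transformation $(1+Y)G_j$ with $v(Y)\ge\frac14$ takes $A$ to a system $A'$ supported on $p\Z$, with
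$$v(A'_n)\ge9|n|/p,\qquad A'_0\equiv(u-\tfrac j2)\sigma\bmod p^{1/2},\qquad v(b')\ge\tfrac32|j|.$$
Thus $A'$ has level $1$ if $v(\Delta')\ge2$. If the scalars are $\Z_p$, then $\lambda'-(u-\frac j2)$ is congruent modulo $p^2$ to the upper left entry of $Q_0$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{elim} with $C=\frac j2\sigma$, $s=\frac32$, $\eta=\frac14$, $c=0$ and the $j$-resonant terms modulo $p$. Then shear. A new exponent $n\neq0$ comes from an exponent of absolute value at least $|n|-\frac{p-1}2\ge6|n|/p$. The congruences follow from the formula for $F'$. Over $\Z_p$, the series $F$, $Y$ and $F'$ are all divisible by $p$.
\end{proof}

\begin{lemma}\label{step}
Let $A$ have level $m$. Let $j\in p^m\Z$ with $|j|<p^{m'}/2$, and let $z\in S$. Assume one of the following:

{\rm(a)} $j\ne0$ and $\Delta=(\frac j2+p^{m'}z)^2$;

{\rm(b)} $j=0$ and $\Delta=p^{2m'}z$;

{\rm(c)} $\lambda=\frac j2+p^{m'}z$ and $v(b)\ge3m'$.

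\noindent Then $A$ is gauge equivalent to a system $A'$ of level $m'$. In case {\rm(b)}, $\Delta'\equiv p^{2m'}z\bmod p^{3m'}$. In the other cases
$$\lambda'\equiv p^{m'}z\bmod p^{\eta},\qquad v(b')\ge\eta+3|j|/p^m,$$
with $\eta=2m'$ in case {\rm(a)} and $\eta=3m'$ in case {\rm(c)}. In case {\rm(c)} the gauge transformation is $(1+Y)G_j$ with $v(Y)\ge2m'$.
\end{lemma}

\begin{proof}
We use Lemma~\ref{elim} with $s=3/p^m$ and the $j$-resonant terms modulo $p^{m'}$, and then apply $G_j$. Put $\lambda^*=\frac j2+p^{m'}z$.

In case (c), take $C=\lambda^*\sigma$. On a non-resonant term $\nabla$ is multiplication by $n$ or $n\pm2\lambda^*$. This is a unit times $p^l$ with $l<m'$, so $c=m'-1$ works.

In case (a), $A_0$ exchanges the vectors $(1,1)$ and $(1,-1)$, with factors $\lambda+b$ and $\lambda-b$. Rescale the second vector by $\gamma=(\lambda+b)/\lambda^*$, whose inverse is $(\lambda-b)/\lambda^*$. This turns $A_0$ into $\lambda^*\sigma$. Since $\lambda^*$ is $j$ times a unit, it lowers valuations by less than $m'$. We continue as in case (c), with $\eta=2m'$.

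In case (b), take $C=A_0$ and $\eta=3m'$. The operator $d=[A_0,\cdot\,]$ satisfies $d^3=4\Delta d$. Hence
$$(n-d)^{-1}=\frac{n^2+nd+d^2-4\Delta}{n(n^2-4\Delta)}\qquad(v(n)<m'),$$
and $c=3m'-3$ works.

In all cases a new exponent $n\ne0$ comes from one of absolute value at least $|n|/2$. So $v(A'_n)\ge\frac32p^{m'-m}|n|/p^{m'}$. This is enough, because $p^{m'-m}\ge11^{m'/2}\ge2^{m'+1}+2$.
\end{proof}

{\bf Remark:} Suppose that $A$ has level $m$ and $v(\Delta-n^2)\ge2m'$ for some $n\in\Z_p$. Then (a) or (b) holds, with $j\equiv2n\bmod p^{m'}$. Indeed, if $v(n)<m'$ we may take $\lambda^*=n(\Delta/n^2)^{1/2}$.

So a singular initial system can be brought to every level in turn. For the first step, Lemma~\ref{test}(a) supplies $j$. Then Lemma~\ref{test}(b) and $v(\Delta')>0$ give $v(\Delta')\ge2$.

\subsection{Rigidity of singular systems}
Let $\Omega\supset\C_p$ be a complete field with ring of integers $\OO_\Omega$. For $g\in\OO_\Omega$, let $\OO_p\langle g\rangle$ denote the image of the Tate algebra.

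\begin{theorem}\label{rigid}
Let $S_0\subset\OO_\Omega$ be a ring which contains $\OO_p\langle u\rangle$ and is generated by $D$ elements as a module over it. Let $A=u\sigma+Q$ be an initial system over $S_0$.

{\rm(a)} Suppose that Lemma~\ref{first} and cases {\rm(a)}, {\rm(b)} of Lemma~\ref{step} bring $A$ to level $m=m_i$ over $\OO_\Omega$. Suppose that the resulting $g=\Delta/p^{2m}$ is congruent modulo $p^L$ to an element of $\OO_p$. Then every element of $S_0$ is within $p^{-L/(2^iD)}$ of $\C_p$.

{\rm(b)} If $A$ is singular, then $S_0=\OO_p$.
\end{theorem}

\begin{proof}
We show that the system of level $m_i$ is defined over a ring $S_i\supset S_0$ generated by $2^iD$ elements over $\OO_p\langle g\rangle$. Such a subring of $\OO_\Omega$ is $p$-adically complete.

In Lemma~\ref{step}, $g$ is a polynomial over $\Z_p$ in the element $z\in\OO_\Omega$. So $S_{i+1}=S_i\cdot\OO_p\langle z\rangle$ has $2^iD$ generators over $\OO_p\langle z\rangle$, and the lemma applies over $S_{i+1}$. The new element $g'$ is congruent to $z^2$ or $z$ modulo $pS_{i+1}$. By successive approximation, $S_{i+1}$ has $2^{i+1}D$ generators over $\OO_p\langle g'\rangle$.

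The first step is similar. Adjoin $z=(u-\frac j2)/p^{1/4}$, use $\Delta'/p^{1/2}\equiv z^2\bmod p^{1/4}$, and then adjoin $\Delta'/p^2$.

Every element of $S_0$ is therefore a root of a monic polynomial of degree $2^iD$ over $\OO_p\langle g\rangle$. Replacing $g$ by the nearby constant and factoring over $\C_p$ proves (a).

If $A$ is singular, Lemma~\ref{test}(b) allows $L=2(m_{i+1}-m_i)$ for every $i$. As $L/2^i\to\infty$, we get (b).
\end{proof}

\subsection{Families defined over $\Z_p$}\label{families}
Here a \emph{disc} is a closed disc in $\OO_p$ with centre in $\Z_p$ and radius in $p^\Z$. A \emph{coordinate} on it is an analytic isomorphism onto $\OO_p$ defined over $\Q_p$. A \emph{family} on the disc is a system over $\Z_p\langle z\rangle$, where $z$ is a coordinate. A family of level $m$ is \emph{linear} if $\lambda/p^m$ is a coordinate and $v(b)\ge3m'$.

Given a linear family on $D$, consider the $p^{m'-m}$ discs
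$$D_j=\{\lambda\equiv\tfrac j2\bmod p^{m'}\},\qquad j\in p^m\Z,\quad|j|<p^{m'}/2.$$
They cover $D\cap\Z_p$, and they contain all singular points of $D$ by Lemma~\ref{test}(c). Lemma~\ref{step}(c) gives a family of level $m'$ on each $D_j$. It is linear if $|j|\ge2^{m'}p^m$.

Now start from an initial system $u\sigma+Q$ over $\Z_p\langle u\rangle$. For $4\le|j|<p/2$, Lemma~\ref{first} gives a linear family of level $1$ on the disc $\frac j2+p\OO_p$. Call these discs \emph{good}. Inductively, if $D$ is good of level $m$, call $D_j$ good when $|j|\ge2^{m'}p^m$. A good disc of level $m$ has radius $p^{-m}$, and $\lambda$ is an isometry on it. The gauge transformation used to reach it is congruent modulo $p$ to a shear.

\begin{prop}\label{good}
The points lying in good discs of every level form a compact set $\mathcal G\subset\Z_p$ of singular points. Its Haar measure is at least a constant $c_p>0$ which depends only on $p$, and $c_p=1-O(1/p)$.
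\end{prop}

\begin{proof}
The measure is at least
$$\Bigl(1-\frac7p\Bigr)\prod_m\Bigl(1-\frac{2^{m'+1}-1}{p^{m'-m}}\Bigr).$$
A linear family of level $m$ is divisible by $p^m$, and the gauge transformations are isometric. So at a point of $\mathcal G$, an inverse of $\theta-A$ would have norm at least $p^m$ for every $m$.
\end{proof}

The next proposition says that the singular set can have interior points only if nearby solutions always come in pairs. We write $\epsilon$ for a variable with $\epsilon^2=0$.

\begin{prop}\label{closed}
Let $A=u\sigma+Q$ be an initial system over $\Z_p\langle\kappa,u\rangle$. Suppose that all points of a neighbourhood of $(\kappa_*,u_*)$ in $\Z_p^2$ are singular. Then there is a disc $D$ such that, for all $\kappa\in\Z_p$ near $\kappa_*$, the points of $D\cap\Z_p$ are singular and the following holds.

Let $u_1\in D$ and $2\nu\in\Z$, and suppose that $\theta-A(\kappa,u_1)$ is not injective on $E_\nu^2$. Then the kernel of $\theta-A(\kappa,u_1+\epsilon)$ on $E_\nu^2[\epsilon]$ has dimension $2$ over $\C_p$. It is killed by $\epsilon$, and $\iota$ does not act on it by a scalar.
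\end{prop}

\begin{proof}
\emph{Step 1: finding a linear family.} Take $\kappa=\kappa_*$ for now. Perform the successive steps at the singular point $u_*$. The same steps can be performed over $\Z_p\langle s\rangle$, with $u=u_*+p^{n_i}s$ at level $m_i$, where $n_1=1$ and $n_{i+1}=n_i+2m_{i+1}$. Indeed, shrinking the disc by $p^{2m'}$ makes $\Delta$ constant modulo $p^{2m'}$. We have $n_i\le4m_i$ and $2^i\le2m_i$.

Fix a large $m=m_i$, and put $h(s)=\Delta(ps)$. Apply Theorem~\ref{rigid}(a), with $S_0=\OO_p\langle u\rangle$, at the Gauss point of the disc $u_*+p^{n_i+1}\OO_p$. There $u$ is at distance $p^{-n_i-1}$ from $\C_p$. So the Gauss valuation $L_0$ of $h-h(0)$ is at most $2m+2^i(n_i+1)=O(m^2)$.

The coefficient of $s^l$ in $h$ is divisible by $p^l$. Hence $dh/ds$ has Gauss valuation $L_1\le2L_0$. Write
$$dh/ds=\sum_lc_l\,s(s-1)\cdots(s-l+1).$$
Then $v(c_l)\ge l$ and $\min v(c_l)=L_1$, so the minimum is attained at some $l\le L_1$. By Mahler's theorem there is $s_0\in\Z_p$ where $dh/ds$ has valuation
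$$L=\min_lv(c_l\,l!)\le2L_1=O(m^2).$$
This is negligible compared with $m'=2^m$.

The function $h$ maps $s_0+p^{L+1}\OO_p$ isomorphically onto $h(s_0)+p^{2L+1}\OO_p$. The image contains an element of $\Z_p$ of valuation at most $2L+1$, and its preimage is singular by hypothesis. By Lemma~\ref{test}(b), the image contains a square $n^2$ with $n\in\Z_p$ and $m\le v(n)\le L$.

Choose $j\equiv2n\bmod p^{2L+1}$ with $2^{m'}p^m\le|j|<p^{m'}/2$. The equation $\Delta=(\frac j2+p^{m'}z)^2$ defines a disc $D$ with coordinate $z$. Lemma~\ref{step}(a) gives a linear family on $D$. We used finitely many open conditions, so the construction gives a linear family on the same $D$ for all $\kappa$ near $\kappa_*$. For $m$ large, $D$ is as close to $u_*$ as we wish. Fix such a $\kappa$ from now on.

\emph{Step 2: linearity persists.} Consider a linear family of level $m$ whose $\Z_p$-points are all singular, and the family of level $m'$ on any $D_j$. By Lemma~\ref{step}(c),
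$$\lambda'\pm b'=p^{m'}(z-z_\pm)U_\pm,\qquad z_\pm\in p^{2m'}\Z_p,\quad U_\pm\in1+p^{2m'}\Z_p\langle z\rangle .$$
Rescaling the vector $(1,-1)$ by $(U_+/U_-)^{1/2}$, we may assume $U_+=U_-$. Then $b'$ has constant valuation $\beta=m'+v(z_+-z_-)$ on $D_j$.

Suppose that $\beta<3\cdot2^{m'}$. Choose $t\in\Z_p$ such that $t(t-1)$ is a non-square unit, and specialise to $z=z_++t(z_--z_+)$. There $v(A'_0)\ge\beta$, and $\Delta'$ is $p^{2\beta}$ times a non-square unit. For all $n\in\Z_p$, the matrix $(n+A_0')/(n^2-\Delta')$ then has valuation at least $-\beta$. This contradicts Lemma~\ref{test}(b). So the new family is linear, for every $j$.

\emph{Step 3: passing to the limit.} The point $u_1$ is singular. By Step~2 it lies in a nested sequence of discs carrying linear families of all successive levels. The gauge transformation from the family on $D$ to level $m_i$ is congruent modulo $p$ to a shear $G_{J_i}$, with $|J_i|<\frac35p^{m_i}$.

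Take a solution of norm $1$ at $u_1$ for the family on $D$. It has a unit coefficient at some exponent $n_0\in\frac12\Z$. At level $m_i$ the system is divisible by $p^{m_i}$, so unit coefficients of a solution occur only at exponents divisible by $p^{m_i}$. Thus $J_i\equiv\pm2n_0\bmod p^{m_i}$, with a fixed sign. It follows that $J_i=\pm2n_0$ for large $i$. So there are only finitely many shears, and they carry our space to $E_0^2$.

The other factors introduced at level $m'$ are $\equiv1\bmod p^{2m'}$ as power series in $z$. The derivative of $z$ with respect to the function $\lambda$ of $D$ has valuation $-m'$. So the gauge transformations converge over $\C_p[\epsilon]$ at $u_1+\epsilon$. Consecutive functions $\lambda$ differ by a constant modulo $p^{3m'}$, so their derivatives converge to a non-zero limit. Their values at $u_1$ tend to $0$. The rest of the system tends to $0$ together with its derivative.

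Hence $\theta-A(\kappa,u_1+\epsilon)$ is gauge equivalent to $\theta-c\epsilon\sigma$ with $c\ne0$. The kernel of this operator on $E_0^2[\epsilon]$ is $\epsilon\C_p^2$, on which $\iota$ exchanges the coordinates.
\end{proof}

\section{Hecke operators as differential operators}

\subsection{Completed homology}\label{facts}
Let $K=\GL_2(\Z_p)$, let $I$ be the upper Iwahori subgroup and $I_1$ its pro-$p$ part, and let $Z_1$ be the group of scalars in $I_1$. Put $\Pi=\mat01p0$. The \emph{torus} is the group of diagonal matrices with Teichm\"uller entries, and $\alpha$ is its positive root. Let $\OO=W(\F)$ and $\Lambda=\OO[[I_1/Z_1]]$, with augmentation ideal $\fa$.

Take the completed homology of the modular curves of tame level $\Gamma_0(N)$, localised at $\rhob$. Let $M$ be the $Z_1$-coinvariants of the part fixed by complex conjugation. It has a faithful action of $\T$, commuting with an action of $\GL_2(\Q_p)/p^\Z$. Classical weights $k\ge2$ always satisfy $k-2\equiv\kappa_0\bmod p-1$. For $\kappa=k-2$ we put
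$$V_\kappa=\mathrm{Sym}^\kappa\C_p^2\otimes\langle\det\rangle^{-\kappa/2}.$$
All homomorphisms are continuous. With the usual normalisations we have the following known facts.

\smallskip
(F1) \cite[\S5.3]{Em}. The module $M$ is finitely generated and projective over $\OO[[K/Z_1]]$. The spaces $\Hom_K(M,V_\kappa)$ and $\Hom_I(M,V_\kappa)$ are the $\rhob$-parts of $S_k(\Gamma_0(N))$ and $S_k(\Gamma_0(Np))$, and $\T$ acts on an eigenform $f$ through $x_f$. On the second space $\Pi$ acts by a multiple of the Atkin--Lehner involution at $p$.

\smallskip
(F2) \cite[Theorem 6.2.13]{Em}, \cite{Pa2,CEG,BB}. Let $R$ be the deformation ring of $\rhob|_{G_{\Q_p}}$ with determinant $\varepsilon\omega^{\kappa_0}$. It is also the pseudo-deformation ring. The $p$-adic Langlands correspondence gives a flat compact $R$-module $P$ with an action of $\GL_2(\Q_p)$, such that $P/\mathfrak m_RP$ is dual to the representation $\pi$ attached to $\rhob|_{G_{\Q_p}}$. We have
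$$M\cong P\widehat\otimes_R\NN$$
for a finitely generated faithful $\T$-module $\NN$, via the natural map $R\to\T$. Suppose that a point of $R$ becomes, after twisting by $\langle\varepsilon\rangle^{\kappa/2}$, irreducible and crystalline with weights $\{0,\kappa+1\}$. Then it is a system of eigenvalues of $R$ on $\Hom_K(P,V_\kappa)$.

\smallskip
(F3) \cite[\S20]{BP}, \cite[Theorem 1.2 and \S\S4--5]{Pa1}. The space $\pi^{I_1}$ is a sum of two characters $\chi,\chi^s$ of the torus, exchanged by $\Pi$, with ratio $\alpha^{\pm a}$. If $\rhob|_{G_{\Q_p}}$ is irreducible, then $\pi/\pi^{I_1}$ is a sum of four uniserial representations of $I$. Their characters, read from the socle, are
$$\chi\alpha^{\pm1},\chi\alpha^{\pm2},\dots\qquad\text{and}\qquad\chi^s\alpha^{\pm1},\chi^s\alpha^{\pm2},\dots.$$
Otherwise $\pi$ is an extension of two principal series, and each of them is a sum of two uniserial representations of $I$. Up to exchanging $\chi$ and $\chi^s$, the characters are $\chi\alpha^i$ and $\chi^s\alpha^{-i}$, with $i=0,1,\dots$ for the subobject and $i=-1,-2,\dots$ for the quotient. In both cases each of the four pieces has infinite length.

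\smallskip
Put $y_+=\frac1{p-1}\sum_{c\in\F_p^\times}[c]^{-1}\mat1{[c]}01\in\fa$ and $y_-=\Pi y_+\Pi^{-1}$. These are eigenvectors for the torus, with inverse characters. They generate the graded ring of $\Lambda/p$, in which $y_+y_--y_-y_+$ is central \cite[\S5]{BHHMS}.

\begin{lemma}\label{rel}
{\rm(a)} The module $P$ is generated over $R[[I_1/Z_1]]$ by a torus eigenvector $\bm_1$ and by $\bm_2=\Pi\bm_1$. There are $h_1,h_2\in\mathfrak m_R$ such that, modulo $\fa^3P$,
$$(y_+y_--y_-y_+)\bm_1\equiv h_1\bm_1,\qquad(y_+y_-+y_-y_+)\bm_1\equiv h_2\bm_1 .$$

{\rm(b)} The module $M$ has a $\Lambda$-basis $\bm_i\otimes\bn_l$, with $i=1,2$ and $1\le l\le d$. The module $\NN$ is generated by $d$ elements over $\OO[[h_1,h_2]]$. In particular $\T$ is finite over that ring.
\end{lemma}

\begin{proof}
(a) The generators are given by (F3) and Nakayama's lemma. Since $a$ is even and $4\le a\le p-5$, (F3) also shows that $\chi$ occurs only once in $\pi[\fa^3]$. By Nakayama's lemma, the eigenspace of $P/\fa^3P$ containing $\bm_1$ is therefore generated by $\bm_1$ over $R$. Both left sides lie in this eigenspace, and they vanish modulo $\fa P$.

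(b) The module $M$ is free over $\Lambda$. Choose the $\bn_l$ so that the $\bm_1\otimes\bn_l$ give a basis of the corresponding eigenspace of $M/(p,\fa)M$.

For a finitely generated $\Lambda/p$-module $M'$, put $e(M')=\lim\frac1n\dim M'/\fa^nM'$. This multiplicity is additive in exact sequences. By (a), the graded module of $M/(p,h_1,h_2)M$ is a quotient of $(\F[y_+,y_-]/(y_+y_-))^{2d}$. So its multiplicity is at most $4d$. By (F3), $e(\pi^\vee)=4$. As $P$ is flat over $R$, every finite quotient of $\NN/(p,h_1,h_2)\NN$ has length at most $d$.
\end{proof}

\subsection{Laurent series}
Put $\zeta=\sqrt p\,\xi$. For $\kappa\in\Z_p$, let $W_\kappa$ be the space $\C_p\langle\xi,\xi^{-1}\rangle$ with the isometric action of $I/Z_1$ given by
$$(g\phi)(\zeta)=\omega(g_{22})^{\kappa_0}\Bigl(\frac{\langle g_{12}\zeta+g_{22}\rangle}{\langle\det g\rangle^{1/2}}\Bigr)^{\kappa}\phi\Bigl(\frac{g_{11}\zeta+g_{21}}{g_{12}\zeta+g_{22}}\Bigr).$$
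For classical $\kappa$, the series with exponents $\ge0$ form a subrepresentation, and so do those with exponents $\le\kappa$. Their intersection is $V_\kappa$. Up to a scalar, $\Pi$ acts on $V_\kappa$ by $\xi^n\mapsto\xi^{\kappa-n}$.

Put $t=\xi\frac d{d\xi}-\frac\kappa2$. The Lie algebra elements $\mat0100$, $\mat00p0$ and $\mat p00{-p}$ act by
$$e_+=\sqrt p\,\xi(\tfrac\kappa2-t),\qquad e_-=\sqrt p\,\xi^{-1}(\tfrac\kappa2+t),\qquad2pt .$$
Conjugation by $\Pi$ corresponds to $\xi\mapsto\xi^{-1}$, $t\mapsto-t$.

Every element of $I_1/Z_1$ is a product of three exponentials of $\Z_p$-multiples of these elements. So an element of $\Lambda$ acts by $\sum\xi^na_n(\kappa,t)$, where $a_n$ is a restricted power series and
\begin{equation}\label{decay}
v(a_n)\ge\min_{i\ge|n|}\bigl(\tfrac i2-v(i!)\bigr).
\end{equation}
The ideal $\fa$ acts with valuation at least $\frac12$, and $y_\pm\equiv e_\pm\bmod p$. Hence, modulo $p^{3/2}$,
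\begin{equation}\label{symbols}
y_+y_--y_-y_+\equiv2pt,\qquad y_+y_-+y_-y_+\equiv p\bigl(\tfrac{\kappa^2}2+\kappa-2t^2\bigr).
\end{equation}

Let $\WW_\kappa=\Hom_I(M,W_\kappa)$. For $\phi\in\WW_\kappa$, the series $\phi(\bm_i\otimes\bn)$ involves only exponents in one class $n_i$ modulo $p-1$. We have $n_1+n_2\equiv\kappa_0$ and $n_1-n_2\equiv\pm a$. Choose an integer $\varrho$ with $2\varrho\equiv n_1-n_2$ and $|2\varrho|\le\frac{p-1}2$. Put $X=\xi^{p-1}$, and define $\theta$ by
$$t=\varrho+(p-1)\theta\quad(i=1),\qquad t=-\varrho+(p-1)\theta\quad(i=2).$$
Evaluation on the basis of $M$ identifies $\WW_\kappa$ with $(E_\nu^2)^d$, where $\nu=(n_1-\varrho-\frac\kappa2)/(p-1)$. For classical $\kappa$ we have $2\nu\in\Z$, and $\iota$ is the involution induced by $\Pi$.

We identify all the spaces $\WW_\kappa$ by means of the monomials $\xi^n$, and call $n$ the \emph{degree} of the corresponding basis vector. Each element of $\T$ then acts by a limit-periodic operator, which is continuous in $\kappa$ for the operator norm.

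Let $\DD_S$ be the ring of operators $\sum X^na_n(\theta)$ with $a_n\in S\langle\theta\rangle$ and $v(a_n)\ge\frac32|n|$. Call such an operator \emph{small} if $v(a_n)\ge\frac12+\frac32|n|$.

A term $X^n$ in an entry of a $2\times2$ matrix comes from a power of $\xi$ with exponent $(p-1)n$ or $(p-1)n\pm2\varrho$. This has absolute value at least $6|n|$; for $p=11$, use that $2\varrho$ is even. By \eqref{decay}, the corresponding coefficient of an element of $\Lambda$ has valuation at least $\frac32+\frac32|n|$ when $n\ne0$. So \emph{the terms in $\fa^3$, and the errors in \eqref{symbols}, are small after division by $p$.}

\subsection{The system attached to the Hecke algebra}
Put
$$u=\frac1{p-1}\Bigl(\frac{h_1}{2p}-\varrho\Bigr),\qquad w=1+\frac{2h_2}p+\Bigl(\frac{h_1}p\Bigr)^2.$$
By Lemma~\ref{rel}, $h_iM\subset\fa^2M$. So $u$ and $w$ act on $\WW_\kappa$ with norm at most $1$, and $\WW_\kappa$ is a Banach module over the affinoid algebra
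$$\cA=\T\otimes_{\OO[[h_1,h_2]]}\C_p\langle u,w\rangle .$$
Let $\cS\subset\cA$ be the image of $\T\otimes\OO_p\langle u,w\rangle$. It is finite over $\OO_p\langle u,w\rangle$.

For $\phi\in\WW_\kappa$ and $\bn\in\NN$, define a bounded linear map
$$\psi_{\phi,\bn}\colon\cA\to E_\nu^2,\qquad c\mapsto\bigl((c\phi)(\bm_1\otimes\bn),\,(c\phi)(\bm_2\otimes\bn)\bigr).$$
The algebra $M_2(\LL_\cA)$ acts on such maps, with $\cA$ acting by precomposition.

\begin{lemma}\label{system}
Fix $\kappa\in\Z_p$. There is an initial system $A=u\sigma+Q$ over $\cS$ such that $\theta-A$ kills every $\psi_{\phi,\bn}$. There is also an element $F\in\cS$ which kills $\WW_\kappa$ and satisfies $F\equiv(w-(\kappa+1)^2)^2\bmod p^{1/2}$.
\end{lemma}

\begin{proof}
Write the first relation of Lemma~\ref{rel} as an equality, with coefficients in $\fa^3R[[I_1/Z_1]]$ that are torus eigenvectors. Together with its conjugate by $\Pi$, it gives an $\iota$-invariant operator killing every $\psi=\psi_{\phi,\bn}$. By \eqref{symbols}, this operator is $2p(p-1)(\sigma\theta-u)$ plus $p$ times a small one. So $\psi$ is killed by $L=\theta-u\sigma-Q^*$, where $Q^*\in M_2(\DD_\cS)$ is small and $\iota L=-L$.

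Let $A\in M_2(\DD_\cS)$ be independent of $\theta$. By Euclidean division and continuity, every $Y\in M_2(\DD_\cS)$ is uniquely of the form
$$Y=q_A(Y)(\theta-A)+r_A(Y),$$
with $r_A(Y)$ independent of $\theta$. If $Y$ is small, so are the quotient and the remainder. The map $A\mapsto u\sigma+r_A(Q^*)$ is a contraction. Its fixed point $A$ is an initial system, the symmetry following from uniqueness. We have
\begin{equation}\label{division}
L=(1-q_A(Q^*))(\theta-A),
\end{equation}
and the first factor is invertible. So $(\theta-A)\psi=0$.

The second relation gives another operator killing $\psi$. Modulo $\theta-A$ and small terms, $t^2$ is congruent to $(h_1/2p)^2$. So by \eqref{symbols} the remainder of this operator, suitably scaled, is a matrix $B$ of Laurent series with
$$B\psi=0,\qquad B\equiv w-(\kappa+1)^2\bmod p^{1/2}.$$
Thus the scalar series $\det B=\sum F_nX^n$ kills $\psi$.

If a scalar series $Y$ kills $\psi$, then so does $\dot Y$, because $\dot Y\psi=\theta(Y\psi)-AY\psi$. Hence $\sum g(n)F_nX^n$ kills $\psi$ for every polynomial $g$, and then for every continuous function $g$ on $\Z_p$. Take for $g$ the indicator function of $p^l\Z_p$, and let $l\to\infty$. We get $F_0\psi=0$, and we set $F=F_0$.
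\end{proof}

\subsection{The spectrum}
Let $\BB_\kappa$ be the closure of $\T\otimes_\OO\C_p$ in the bounded operators on $\WW_\kappa$. Let $Z_\kappa$ be its Berkovich spectrum \cite[Chapter~1]{Ber}.

\begin{theorem}\label{spectrum}
Every point of $Z_\kappa$ is a $\C_p$-point, so $Z_\kappa$ is a compact subset of $\XX$. The indicator function of each open and closed subset $U\subset Z_\kappa$ is the Gelfand transform of an idempotent $\be_U\in\BB_\kappa$.
\end{theorem}

\begin{proof}
Let $\cA'=\cA/(F)$, let $Y$ be its Berkovich spectrum, and let $\Sigma\subset Y$ be the set where $A$ is singular. An inverse of $\theta-A$ at a point can be approximated by an element defined near that point. So it extends to an affinoid neighbourhood, and $\Sigma$ is compact.

At a point of $Y$, the image of $\cS$ in the residue field is finite over $\OO_p\langle u\rangle$, by the shape of $F$. By Theorem~\ref{rigid}(b), $\Sigma$ consists of $\C_p$-points.

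We claim that any $c\in\cA'$ with $|c|<1$ on $\Sigma$ is power-bounded on $\WW_\kappa$. Cover $Y$ by $Y_0=\{|c|\le1\}$ and $Y_1=\{|c|\ge1\}$. Tate's acyclicity theorem remains true after completed tensor product with $M_2(\LL_{\Q_p})$. So the local inverses of $\theta-A$ glue to an inverse over $Y_1$. The elements $c^n(\theta-A)^{-1}$ are bounded on $Y_0\cap Y_1$. By acyclicity again, they can be written as $a_{0,n}+a_{1,n}$, with $a_{i,n}$ defined on $Y_i$ and bounded independently of $n$.

The elements $c^n-a_{0,n}(\theta-A)$ on $Y_0$ and $a_{1,n}(\theta-A)$ on $Y_1$ glue to a bounded sequence $r_n\in M_2(\LL_{\cA'})$. Moreover $c^n-r_n$ is a left multiple of $\theta-A$, the factor being $a_{0,n}$ on $Y_0$ and $c^n(\theta-A)^{-1}-a_{1,n}$ on $Y_1$. Therefore
$$\psi_{c^n\phi,\bn}=c^n\psi_{\phi,\bn}=r_n\psi_{\phi,\bn},$$
which proves the claim.

It follows that $|c(x)|\le\sup_\Sigma|c|$ for all $x\in Z_\kappa$ and $c\in\cA'$. The image of $\cA'$ is dense in the continuous functions $\Sigma\to\C_p$, by Kaplansky's Stone--Weierstrass theorem. So $x$ is a bounded multiplicative seminorm on that algebra of functions, and hence is a point of $\Sigma$.

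Given $U$, choose $c\in\T\otimes\C_p$ with $|c-1_U|<1$ on $Z_\kappa$. Then $c^2-c$ is topologically nilpotent in $\BB_\kappa$, and we may take
\begin{equation}\label{idem}
\be_U=\tfrac12+\tfrac12(2c-1)\bigl(1+4(c^2-c)\bigr)^{-1/2}.\qedhere
\end{equation}
\end{proof}

\section{Density theorems}

\subsection{Equidistribution}
Let $B$ be a bounded operator on $\WW=\WW_\kappa$, and let $V$ be a subspace. Denote by $\rker(B,V)$ the reduction, modulo the maximal ideal of $\OO_p$, of
$$\{\phi\in V:\ \|\phi\|\le1,\ \|B\phi\|<1\}.$$
It does not change if $B$ is altered by an operator of norm less than $1$. Suppose that $V$ is finite-dimensional and stable under $B$. Then $\dim\rker(B,V)$ is the number of elementary divisors of $B|_V$ of absolute value less than $1$.

\begin{lemma}\label{count}
Let $B$ be limit-periodic. There is a rational number $\delta(B)$, which is positive if $\rker(B,\WW)\ne0$, such that
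$$\dim\rker(B,V)=\delta(B)\dim V+O(1)$$
as $V$ runs through the spaces $\Hom_K(M,V_{k-2})$ and $\Hom_I(M,V_{k-2})$.
\end{lemma}

\begin{proof}
We first show that there is an integer $\ell$ with two properties:
\begin{itemize}
\item $\dim V=2d\ell/(p-1)+O(1)$;
\item each basis vector of degree $n\in[0,\ell)$ is within $p^{-(\ell-n)/2}$ of $V$.
\end{itemize}
For $I$, take $\ell=k-1$. For $K$, take $\ell=\lfloor(k-1)/(p+1)\rfloor$. Taking jets at the $p+1$ points of $\mathbb P^1(\F_p)$ gives a surjection
$$\mathrm{Sym}^{k-2}\F^2\to\mathrm{Ind}_I^K\bigl(\F[\zeta]/\zeta^\ell\bigr),$$
whose kernel has dimension at most $p$. As $M$ is projective, this gives the formula for $\dim V$.

By Nakayama's lemma it also shows the following. Among the $K$-maps from $M$ to polynomials in $\zeta$ over $\OO$, the coordinates of degree less than $\ell$ can be prescribed freely in $\OO$. Prescribe one coordinate $\zeta^n$ and make the others zero. Since $\zeta=\sqrt p\,\xi$, dividing by $p^{n/2}$ gives the required approximation.

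Choose $q=p^l$ such that $B$ is at distance less than $1$ from a band matrix commuting with $X^q$. The reduction of $\WW$ is free of rank $2dq$ over $\overline\F_p[X^{\pm q}]$. The space $\rker(B,\WW)$ is a submodule, say of rank $r$. Put $\delta(B)=r/(2dq)$.

This submodule projects injectively to some $r$ of the $2dq$ coordinates. So it meets the span of the degrees in $[0,\ell)$ in dimension at most $r\ell/((p-1)q)+O(1)$. That span has bounded codimension in the reduction of $V$, which gives the upper bound.

For the lower bound, lift a basis of the submodule to finitely supported vectors $\phi_i$ with $\|B\phi_i\|<1$. Consider their translates by powers of $X^q$ which are supported in $[0,\ell)$. All but $O(1)$ of them are within less than $1/\max(1,\|B\|)$ of $V$, and these give independent elements of $\rker(B,V)$.
\end{proof}

Let $\FF_k$ be a basis of $\T$-eigenforms of the $\rhob$-part of $S_k(\Gamma_0(N))$.

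\begin{theorem}\label{equi}
For each $\kappa\in\Z_p$ there is a probability measure $\mu_\kappa$ on $\XX$, with support $Z_\kappa$, with the following property. Let $m\ge1$ be any integer, and let $U\subset\XX$ be a congruence class modulo $p^m$. Then $\kappa\mapsto\mu_\kappa(U)$ is locally constant with rational values, and
$$\#\{f\in\FF_k:x_f\in U\}=\mu_{k-2}(U)\,\#\FF_k+O(1).$$
The implied constant depends only on $N$, $\rhob$ and $m$. The same formula holds for the forms of level $\Gamma_0(Np)$, and for the $p$-new forms with a given Atkin--Lehner sign at $p$.

The set $Z_\kappa$ consists of the limits of sequences $x_{f_n}$ with $f_n\in\FF_{k_n}$ and $k_n-2\to\kappa$ in $\Z_p$. The set $Z=\bigcup_\kappa Z_\kappa$ is compact.
\end{theorem}

\begin{proof}
Fix $\kappa$ and $m$. Partition $Z_\kappa$ into finitely many non-empty sets $U_i$ according to the class modulo $p^{m+1}$. Put
$$\mu_\kappa(U_i)=\delta(1-\be_{U_i}).$$
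This number is positive, because $\be_{U_i}\ne0$.

Choose $c\in\T\otimes\C_p$ very close to $\be_{U_i}$ in $\BB_\kappa$. For $\kappa'$ near $\kappa$, formula \eqref{idem} then defines an idempotent $\be_i(\kappa')\in\BB_{\kappa'}$ close to $\be_{U_i}$. These idempotents are almost orthogonal, and their sum is close to $1$. So for $k-2$ near $\kappa$, each eigenform of weight $k$ is fixed by exactly one of them.

Let $T$ be one of finitely many topological generators of $\T$, and let $x\in U_i$. The operator $(T-x(T))\be_{U_i}$ has spectral radius less than $p^{-m}$. This is an open condition. So for $k-2$ near $\kappa$, the eigenforms fixed by $\be_i(k-2)$ are congruent to $x$ modulo $p^m$. If $V$ is the space of forms, their number is
$$\dim\rker(1-\be_i(k-2),V)=\dim\rker(1-\be_{U_i},V)=\mu_\kappa(U_i)\dim V+O(1).$$

These counts are additive, so $\mu_\kappa$ is a probability measure with support $Z_\kappa$. We have shown that for all $k-2$ in a neighbourhood of $\kappa$, the class $U$ contains $\mu_\kappa(U)\dim V+O(1)$ forms, and contains none if $U\cap Z_\kappa=\emptyset$. Large weights are dense in $\Z_p$, so $\mu_\kappa(U)$ is locally constant in $\kappa$. The uniformity of the error and the last two assertions follow from the compactness of $\Z_p$.

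It remains to treat the signs. Let $V^\pm$ be the eigenspaces of $\iota$ on $V=\Hom_I(M,V_{k-2})$. The involution $\iota$ commutes with $\be_i(k-2)$, and sends degree $n$ to degree $k-2-n$. In the lower bound of Lemma~\ref{count}, use the vectors $\phi\pm\iota\phi$, with $\phi$ a translate supported in degrees $[0,\frac{k-2}2)$. This shows that $\be_i(k-2)$ has rank at least $\frac12\mu_\kappa(U_i)\dim V-O(1)$ on each of $V^\pm$. The sum of the two ranks is known, so we have equality up to $O(1)$. Finally, the old forms contribute one copy of $\FF_k$ to each sign.
\end{proof}

\begin{cor}\label{twins}
Fix $m$. With a number of exceptions bounded independently of $k$, the $p$-new eigenforms of weight $k$ and level $\Gamma_0(Np)$ lifting $\rhob$ can be arranged in pairs with opposite Atkin--Lehner signs at $p$ and with traces of Galois congruent modulo $p^m$. \qed
\end{cor}

\subsection{A local criterion for limits}
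Call $\rho$ \emph{pro-modular of tame level $N$} if $\rho=\rho_x\otimes\eta$, where $x\in\XX$ and $\eta$ is a continuous character, unramified outside $p$, with trivial reduction.

\begin{theorem}\label{local}
For such a representation $\rho$, the following are equivalent:
\begin{itemize}
\item[(i)] $\rho$ is a limit of representations $\rho_{f_n}$, with $f_n$ eigenforms of level $\Gamma_0(N)$;
\item[(ii)] $\rho|_{G_{\Q_p}}$ is a limit of irreducible crystalline representations with Hodge--Tate weights $\{0,k_n-1\}$, where $k_n\ge2$.
\end{itemize}
\end{theorem}

\begin{proof}
In either case, convergence of the determinants shows that $k_n-2\equiv\kappa_0\bmod p-1$ for large $n$, that $\kappa_n=k_n-2$ tends to some $\kappa\in\Z_p$, and that $\eta=\langle\varepsilon\rangle^{\kappa/2}$. By Theorem~\ref{equi}, (i) is then equivalent to $x\in Z_\kappa$.

Suppose that $x\in Z_\kappa$. Each neighbourhood of $x$ contains $\gg k$ forms of weight $k$, for $k$ large and $k-2$ near $\kappa$. By Hida's theorem only $O(1)$ of them are ordinary. The others are irreducible and crystalline at $p$, so (ii) holds.

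Conversely, assume (ii). Twist the $n$th representation by $\langle\varepsilon\rangle^{-\kappa_n/2}$, and by an unramified character tending to $1$, so as to fix the determinant. We obtain points $x_n$ of $R$ with $x_n\equiv x|_R\bmod p^{l_n}$, where $l_n\to\infty$. By (F2) there is $\phi_n\in\Hom_I(P,W_{\kappa_n})$ of norm $1$ on which $R$ acts through $x_n$.

Since $\NN$ is finitely generated and faithful, there is a map $g\colon\NN\to\OO_p$ which is $\T$-linear through $x$ and takes a unit value. The rule $\bm\otimes\bn\mapsto g(\bn)\phi_n(\bm)$ defines an $I$-map on $M$ modulo $p^{l_n}$. By projectivity it lifts to a vector $\phi\in\WW_{\kappa_n}$ of norm $1$, and
$$\|c\phi-x(c)\phi\|\le p^{-l_n}\qquad\text{for all }c\in\T\otimes\OO_p .$$
Letting $n\to\infty$, we see that $|x(c)|$ is at most the norm of $c$ on $\WW_\kappa$. So $x$ extends to $\BB_\kappa$, that is, $x\in Z_\kappa$.
\end{proof}

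\subsection{The closure of the infinite fern}
Call $\rhob$ \emph{primitive} if $\F=\F_p$ and the integer $d$ of Lemma~\ref{rel} is $1$.

The integer $d$ is the sum of the multiplicities in $M$ of the two Serre weights occurring in a principal series of $\GL_2(\F_p)$. If $\rhob|_{G_{\Q_p}}$ is reducible, only one of them is a weight of $\rhob$ \cite{Ed}. In that case $d=1$ when the twist of $\rhob$ of Serre weight $a+2$ occurs just once in $S_{a+2}(\Gamma_0(N))$.

\begin{theorem}\label{fern}
Suppose that $\rhob$ is primitive. Then $\T=\Z_p[[h_1,h_2]]$, and $(u,w)$ identifies $\XX(\Z_p)$ with $\Z_p^2$.

{\rm(a)} The set $Z\cap\XX(\Z_p)$ has positive Haar measure. This measure is $\frac12+O(\frac1p)$, with an absolute constant.

{\rm(b)} The set $Z\cap\XX(\Z_p)$ is nowhere dense in $\XX(\Z_p)$.

{\rm(c)} For each $\kappa$, the function $u$ is injective on $Z_\kappa$. The measure $u_*\mu_\kappa$ coincides with Haar measure on a compact subset of $\Z_p$ of measure at least $c_p=1-O(\frac1p)$.
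\end{theorem}

\begin{proof}
By Lemma~\ref{rel}(b), $\T$ is a quotient of $\Z_p[[h_1,h_2]]$. We may write the relations of Lemma~\ref{rel}(a), in $M$, with coefficients in $\fa^3\Lambda$. Then $u$ and $w$ act on $\WW_\kappa=E_\nu^2$ by commuting $\iota$-invariant operators $H_u,H_w\in M_2(\DD_{\Z_p\langle\kappa\rangle})$. Their coefficients lie in $\Z_p$ because only even powers of $\xi$ occur. By \eqref{symbols},
$$H_u\equiv\sigma\theta,\qquad H_w\equiv(\kappa+1)^2\pmod p .$$
The division \eqref{division} gives an initial system $A$ over $\Z_p\langle\kappa,u\rangle$ with
\begin{equation}\label{Hu}
H_u-u=\sigma(1+\text{small})(\theta-A).
\end{equation}

\emph{The function $w$.} The left ideal generated by $\theta-A$ is stable under right multiplication by $H_w$. So the remainder $B=r_A(H_w)$ satisfies $\dot B=[A,B]$ and $\iota B=B$. Its trace is constant in $X$, say $2\Phi(\kappa,u)$.

We claim that $B=\Phi$. If not, divide $B-\Phi$ by a power of $p$ so that it is integral and non-zero modulo $p$. As $A\equiv u\sigma$, the differential equation shows that it is congruent to $\beta(X)\sigma$ for some Laurent polynomial $\beta$ over $\F_p[\kappa,u]$. Its determinant is constant in $X$, so $\beta$ is constant. Then $\iota$-invariance gives $\beta=0$, a contradiction.

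It follows that $H_w=\Phi(\kappa,H_u)$, where $\Phi\in\Z_p\langle\kappa,u\rangle$ and $\Phi\equiv(\kappa+1)^2\bmod p$. In particular $u$ is injective on $Z_\kappa$.

The set $u(Z_\kappa)$ is exactly the singular set of $A(\kappa,\cdot)$. Indeed, if $u_1$ is singular, then $H_u-u_1$ is not invertible in $\BB_\kappa$, so it vanishes at a point of $Z_\kappa$. If $u_1$ is not singular, then the eigenvalues of $H_u$ stay away from $u_1$ in all weights near $\kappa$. Theorem~\ref{equi} then gives $u_1\notin u(Z_\kappa)$.

So $Z\cap\XX(\Z_p)$ is the image of the compact set $\widetilde Z\subset\Z_p^2$ of singular points $(\kappa,u)$ under
$$\Psi(\kappa,u)=(u,\Phi(\kappa,u)).$$

\emph{Proof of {\rm(a)}.} On the image of $\Psi$, the function $w$ is a square modulo $p$. So the measure is at most $\frac{p+1}{2p}$. On the set where $\kappa+1\equiv1,\dots,\frac{p-1}2\bmod p$, the map $\Psi$ is injective and preserves measure. By Proposition~\ref{good} and Fubini's theorem, the measure is at least $\frac{p-1}{2p}c_p$. A non-zero power series cannot vanish on a set of positive measure, so $\T=\Z_p[[h_1,h_2]]$.

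\emph{Proof of {\rm(c)}.} Let $D$ be a good disc of level $m$ as in \S\ref{families}, and let $u_0\in D_j\cap\Z_p$. Take $u_1$ with $v(u_1-u_0)=s$, where $m'-1<s<m'$. Then $\lambda_1=\lambda(u_1)$ is at distance $p^{-s}$ from $\Z_p$. By \eqref{Hu} and the linearity of the family,
$$\|(H_u-u_1)\phi\|=\|(\theta-\lambda_1\sigma)G^{-1}\phi\|,$$
where $G$ is congruent to a shear modulo $p$. So for rational $r\ge0$, the number $\delta((H_u-u_1)/p^r)$ is the measure of $\{n\in\Z_p:v(n-\lambda_1)>r\}$.

Let $k\to\infty$ with $k-2\to\kappa$. Lemma~\ref{count} gives the limiting distribution of the elementary divisors of $H_u-u_1$ on forms of weight $k$, and their valuations are at most $s$. Their product is the determinant. Computing it also from the eigenvalues, by Theorem~\ref{equi}, we get
\begin{equation}\label{thouless}
\int v(u_1-u(x))\,d\mu_\kappa(x)=\int_{\Z_p}v(n-\lambda_1)\,dn .
\end{equation}
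All singular points of $D$ lie in the discs $D_{j'}$. So $v(u_0-u(x))$ never lies strictly between $m'-1$ and $m'$, and \eqref{thouless} reads
$$\int\min\bigl(s,v(u_0-u(x))\bigr)\,d\mu_\kappa(x)=\int_{\Z_p}\min(s,v(n))\,dn .$$
Comparing slopes in $s$ gives $u_*\mu_\kappa(D_j)=p^{-m'}$. Thus $u_*\mu_\kappa$ is Haar measure on the set $\mathcal G$ of Proposition~\ref{good}.

\emph{Proof of {\rm(b)}.} The map $\Psi$ has degree two, and its critical values form a closed set with empty interior. Away from them, $\Psi$ is a local homeomorphism with finite fibres. Since $\widetilde Z$ is closed, it is enough to show that $\widetilde Z$ has no interior point $(\kappa_*,u_*)$.

Suppose that it has one, and take $D$ from Proposition~\ref{closed}. The disc $D$ meets $u(Z_{\kappa_*})$. By Theorem~\ref{equi}, there is a $p$-new eigenform $f$ with $\kappa=k-2$ close to $\kappa_*$ and $u_1=u(x_f)\in D$. Put $H=H_u-u_1$, acting on $\WW_\kappa$. The kernel of $H-\epsilon$ on $\WW_\kappa[\epsilon]$ is $\{H\phi+\epsilon\phi:H^2\phi=0\}$. So by Proposition~\ref{closed},
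$$\mathcal K:=\ker H=\ker H^2$$
has dimension $2$, and $\iota$ is not scalar on it.

Let $V=\Hom_I(M,V_\kappa)$. As $u$ is injective on $Z_\kappa$, the space $\mathcal K\cap V$ is the $\T$-eigenspace of $f$. Since $f$ is new at $p$, the involution $\iota$ is scalar on this eigenspace. So there is $\phi\in\mathcal K$ with $\phi\notin V$.

Let $\WW^+$ and $\WW^-$ be the subspaces of $\WW_\kappa$ of degrees $\ge0$ and $\le\kappa$. They are stable under $H$ and exchanged by $\iota$, and their intersection is $V$. Write $\phi=\phi^++\phi^-$ with $\phi^\pm\in\WW^\pm$. Applying $\iota$ if necessary, we may assume $\phi^+\notin V$. We have $H\phi^+=-H\phi^-\in V$.

After changing $\phi^+$ by an element of $V$, we may assume that $H\phi^+$ lies in the generalised kernel of $H$ on $V$. Then $\phi^+\in\mathcal K$. Now $f$, $\phi^+$ and $\iota\phi^+$ are three independent elements of $\mathcal K$, which is a contradiction.
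\end{proof}

\noindent{\bf Remarks:}

1. Take $N=1$, and let $\rhob$ come from Ramanujan's form, so that $a=10$. Then $\rhob$ is generic and primitive for every $p\ge17$, $p\ne691$, at which it is ordinary and locally non-split. This includes $17$ and $19$, since there is no companion form of weight $6$ or $8$ \cite{Gr}. The deformation problem is unobstructed \cite{We}, so $\T$ is the universal deformation ring with fixed determinant. Theorem~\ref{local} then applies to every deformation of $\rhob$ unramified outside $p$.

2. Allowing twists by $\langle\varepsilon\rangle^s$, $s\in\Z_p$, replaces $Z$ by $Z\times\Z_p$. So Theorem~\ref{fern} also describes the closure of the modular points among the $\Z_p$-points of the three-dimensional deformation space considered in \cite{GM}.

3. We do not treat $p\le7$, or residual representations that are split or non-generic at $p$. Genericity is what makes the system of Lemma~\ref{system} a small perturbation of a diagonal one.

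\end{document}
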